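\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb,amscd}
\usepackage[top=3cm,left=2.5cm,right=3cm,bottom=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Id}{\mathrm{Id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture*}{Lubin's conjecture}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\title{Commuting pairs of $p$-adic power series and Lubin's conjecture}
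\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a noninvertible $p$-adic power series of finite Weierstrass degree whose iterates have simple roots. We prove that if $f$ commutes with a nonzero series with which it shares no iterate, then both are endomorphisms of a formal group. This establishes Lubin's conjecture for all heights and over all $p$-adic fields. We also obtain a version in several variables, and a criterion for a pair with multiple roots to be the quotient of a pair of endomorphisms of a formal group.
\end{abstract}

\maketitle

\section{Introduction and main results}

Since the work of Fatou, Julia and Ritt (\cite{fatou}, \cite{julia}, \cite{ritt}, see also \cite{eremenko}) it has been understood that the equation
\begin{equation} \label{eq:commutation}
f \circ g = g \circ f
\end{equation}
has few solutions. Two complex rational functions of degree at least $2$ that satisfy it either have a common iterate or are induced by affine maps of an algebraic group. Dinh and Sibony \cite{dinh-sibony} and Kaufmann \cite{kaufmann} obtained results of the same nature on higher dimensional projective spaces.

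Lubin \cite{lubin} began the study of (\ref{eq:commutation}) on the $p$-adic open unit disc $\D$. Let $K$ be a finite extension of $\Q_p$, with ring of integers $\cO$ and uniformizer $\pi$. A series $f \in X\cO[[X]]$ acts on $\D$, and it is invertible for composition when $f'(0)$ is a unit. The endomorphisms of a one-dimensional formal group over $\cO$ commute with each other, and Lubin observed that whenever an invertible series commutes with a noninvertible one, there seems to be ``a formal group somehow in the background''. Some care is needed in making this precise, since quotients of formal groups, such as the one giving the Chebyshev polynomials, also produce commuting series. These examples have multiple roots, and the conjecture is usually stated as follows.

\begin{conjecture*}
Let $f,u \in X\cO[[X]]$ be commuting series, with $u$ invertible of infinite order. Assume that $f$ is noninvertible and nonzero modulo $\pi$, and that its iterates have only simple roots in $\D$. Then $f$ and $u$ are endomorphisms of a formal group over $\cO$.
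\end{conjecture*}

This formulation goes back to Sarkis (\cite{sarkis05}, \cite{sarkis10}), who took $f'(0)$ to be a uniformizer. After work of Li \cite{li96}, of Laubie, Movahhedi and Salinier \cite{lms} and of Sarkis, the case of height one over $\Z_p$ was settled by Specter \cite{specter} using $p$-adic Hodge theory. Debaisieux \cite{debaisieux} extended this approach, still in height one, to ramified base fields. In another direction, Hsia and Li \cite{hsia-li} and Berger (\cite{berger16}, \cite{berger19}) obtained the conclusion for commuting families in which every unit of $\cO$ occurs as a multiplier, and Poyeton \cite{poyeton} treated certain families coming from the field of norms. The formal groups found in all these works are of Lubin--Tate type. To the best of our knowledge, the conjecture has remained open for a single pair of arbitrary height.

In this paper we prove it. We do not need the second series to be invertible, and we only ask that
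\begin{equation} \label{eq:disjoint} \tag{$\star$}
f^{\circ n} \neq g^{\circ m} \quad \text{for all } n \geq 0 \text{ and } m \geq 1.
\end{equation}
Here $f^{\circ n}$ is the $n$-th iterate and $f^{\circ 0} = X$. If $f$ is noninvertible and $g$ is invertible, then (\ref{eq:disjoint}) says that $g$ has infinite order.

\begin{theorem} \label{thm:main}
Let $f,g \in X\cO[[X]]$ be nonzero commuting series satisfying {\rm (\ref{eq:disjoint})}. Assume that $f$ is noninvertible and nonzero modulo $\pi$, and that its iterates have only simple roots in $\D$. Then there is a unique formal group over $\cO$ having $f$ and $g$ as endomorphisms. It has finite height.
\end{theorem}

Suppose now that multiple roots are allowed, but that $f'(0) \neq 0$. The order of vanishing of $f^{\circ n}$ at one of its roots $\alpha$ does not depend on $n$, and we call it the \emph{multiplicity} $m(\alpha)$. Following Li \cite{li97}, we say that $f$ is \emph{semiconjugate} to $\widetilde f$ by a nonzero series $h$ without constant term if the square
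$$\begin{CD}
\D @>{\widetilde f}>> \D \\
@V{h}VV @VV{h}V \\
\D @>{f}>> \D
\end{CD}$$
is commutative. The coefficients of $\widetilde f$ and $h$ are integers of a finite extension of $K$.

\begin{theorem} \label{thm:multiple}
Let $f,g \in X\cO[[X]]$ be nonzero commuting series satisfying {\rm (\ref{eq:disjoint})}. Assume that $0<|f'(0)|<1$ and that $f$ is nonzero modulo $\pi$. The following are equivalent.
\begin{enumerate}
\item All but finitely many roots of the iterates of $f$ have the same multiplicity $e$.
\item The series $f$ and $g$ are semiconjugate, by the same series $h$, to endomorphisms of a formal group $F$ of finite height over the integers of a finite extension of $K$.
\end{enumerate}
In this case one can take for $h$ the quotient of $F$ by a cyclic group of automorphisms of order $e$.
\end{theorem}

It is expected that (2) always holds, see \cite{berger19}. We do not prove this. We show that (1) is automatic when $f'$ is nonzero modulo $\pi^2$ (Proposition \ref{prop:count}).

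The argument for Theorem \ref{thm:main} also works on the polydisc $\D^k$. The terminology in the next statement is recalled in Section \ref{sec:general}.

\begin{theorem} \label{thm:several}
Let $f$ and $u$ be commuting endomorphisms of $\D^k$ over $\cO$. Assume that $f$ is finite and that $Df \in \lambda \cdot \GL_k(\cO[[X]])$ for some $\lambda \in K$ with $0<|\lambda|<1$. Assume also that $u$ is invertible and that no eigenvalue of $Du(0)$ is a root of unity. Then $f$ and $u$ are endomorphisms of a commutative formal group over $\cO$ of dimension $k$ and finite height.
\end{theorem}

When $Df(0) \in \lambda \cdot \GL_k(\cO)$, the hypothesis on $Df$ is necessary for the conclusion.

Our plan is borrowed from Kaufmann's study of commuting endomorphisms of $\pr^2$ of equal degree \cite{kaufmann}. There, the two maps are put in normal form at a common fixed point, the powers of their quotient are shown to stay in a compact group, and the elements of this group close to the identity force a homogeneous structure on the Julia set. In our setting the normal form is given by Lubin's logarithm $L$, and Gauss norms play the role of the Green current. When $|f'(0)| = |g'(0)|$, a compactness argument shows that some power of the formal series $g \circ f^{-1}$ is an automorphism $u$ of the whole disc (Proposition \ref{prop:unit}). By (\ref{eq:disjoint}) it has infinite order, so it has iterates $w \neq X$ arbitrarily close to the identity.

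The new step is the way these iterates are used. When the roots are simple, $L$ defines an affine structure on the disc, and for $w$ close to the identity the point $w(w(x))$ is nearly the reflection of $x$ in $w(x)$. The graphs of the maps $w$ are numerous enough to detect the integrality of a series in two variables. We deduce that the reflection $L^{-1}(2L(Z) - L(X))$ has coefficients in $\cO$, and the group law is recovered from it (Theorem \ref{thm:integrality}). The use of such a family of graphs is reminiscent of Chai's rigidity theorem \cite{chai}, where the group is given in advance. No Galois representation is involved. For multiple roots we pass to a cyclic cover, as Berger does in \cite{berger19} with the substitution $X \mapsto X^e$. Our cover may be wildly ramified, and we use the dynamics to prove that it is again a disc (Section \ref{sec:multiple}).

\section{Endomorphisms of the $p$-adic polydisc: general facts} \label{sec:general}

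Let $\Kb$ be an algebraic closure of $K$, let $\kappa = \cO/\pi\cO$, and let $v$ be the valuation with $v(\pi)=1$. Set $\D = \{x \in \Kb : |x|<1\}$. For $X = (X_1,\ldots,X_k)$ we write
$$\A = \cO[[X]] \quad \text{and} \quad \A_K = \A[1/\pi].$$
The elements of $\A_K$ are the \emph{bounded} series. The Gauss norm $\|a\|$ of such a series is the largest absolute value of its coefficients. A series, or a tuple of series, is \emph{integral} if its coefficients lie in $\cO$, and a bar then denotes reduction modulo $\pi$. For $j \in \N^k$ and a $k$-tuple $P$ we put $|j| = j_1+\cdots+j_k$ and $P^j = P_1^{j_1}\cdots P_k^{j_k}$.

An \emph{endomorphism} of $\D^k$ is a tuple $P \in \A^k$ with $P(0)=0$. It is invertible if $DP(0) \in \GL_k(\cO)$. It is \emph{finite} if $\kappa[[X]]/(\overline P_1,\ldots,\overline P_k)$ has finite dimension over $\kappa$. A composition of finite endomorphisms is finite.

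\begin{lemma} \label{lemma:finite}
Let $P$ be a finite endomorphism, let $I \subset \A$ be the ideal generated by its components, and let $N \geq 0$.
\begin{enumerate}
\item The monomials $P^j$ with $|j|=N$ form a basis of $I^N/I^{N+1}$ over $\A/I$.
\item The $\cO$-module $\A/I^N$ is free of finite rank. In particular $\A \cap I^N\A_K = I^N$.
\item We have $\|a \circ P\| = \|a\|$ for every $a \in \A_K$.
\end{enumerate}
\end{lemma}

\begin{proof}
The elements $P_1,\ldots,P_k,\pi$ form a system of parameters of the regular local ring $\A$, hence a regular sequence. This gives (1) and shows that $\A/I$ is finite and torsion free over $\cO$. Then (2) follows by induction on $N$. Finally, $\overline P$ is a system of parameters of $\kappa[[X]]$, so substitution of $\overline P$ is injective on $\kappa[[X]]$. This gives (3).
\end{proof}

\subsection*{Series in one variable}
For $k=1$, an endomorphism $f$ is finite if and only if $\overline f \neq 0$. The order $q$ of $\overline f$ is then the \emph{Weierstrass degree} of $f$, and every point of $\D$ has $q$ preimages counted with multiplicity.

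For a nonzero series $h = \sum h_iX^i \in K[[X]]$ converging on $\D$ and for $0<r<1$, put $|h|_r = \max_i |h_i|r^i$. We will use the following consequences of the theory of Newton polygons, see \cite{lazard}.

\begin{proposition} \label{prop:newton}
Let $h$ be as above.
\begin{enumerate}
\item The series $h$ has finitely many zeros in each disc $\{|x| \leq r\}$ with $r<1$. Their absolute values are determined by the function $r \mapsto |h|_r$. If $h$ has no zero of absolute value $|x|>0$, then $|h(x)| = |h|_{|x|}$.
\item If $f$ is a nonzero endomorphism, then $|h \circ f|_r = |h|_{|f|_r}$.
\item The series $h$ is bounded if and only if it has finitely many zeros in $\D$. If moreover $h(0) \neq 0$, the product of their absolute values, with multiplicities, is $|h(0)|/\|h\|$.
\end{enumerate}
\end{proposition}

\subsection*{Formal groups}
A commutative formal group $F$ of dimension $k$ over $\cO$ has a unique logarithm $\log_F \in K[[X]]^k$, tangent to the identity, such that
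$$F(X,Y) = \log_F^{-1}\big(\log_F(X) + \log_F(Y)\big).$$
The matrix $D\log_F$ is integral. An endomorphism $g$ of $\D^k$ is an endomorphism of $F$ if and only if $\log_F \circ\, g = Dg(0)\log_F$. The group has \emph{finite height} if multiplication by $p$ is finite. We refer to \cite{hazewinkel} for these facts.

\section{Expansions along a finite map}

The next proposition is the source of all our integrality statements.

\begin{proposition} \label{prop:division}
Let $P$ be a finite endomorphism of $\D^k$ and $I$ the ideal generated by its components. Let $Q \in \A$ and let $(a_j)_{j \in \N^k}$ be a family in $\A_K$. Suppose that for every zero $\alpha \in \D^k$ of $P$ we have
$$Q = \sum_j a_j P^j \quad \text{in } \Kb[[X-\alpha]].$$
If $a_j \in \A$ for all $|j|<N$, then $a_j \in \A + I\A_K$ for all $|j|=N$.
\end{proposition}

\begin{proof}
The algebra $\A_K/I^{N+1}\A_K$ has finite dimension over $K$. Its maximal ideals are the kernels of evaluation at the zeros $\alpha$ of $P$, and the completion of $\A_K$ at such an ideal is $K(\alpha)[[X-\alpha]]$. Membership in $I^{N+1}\A_K$ can therefore be tested in the rings $\Kb[[X-\alpha]]$, and we get
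$$Q - \sum_{|j| \leq N} a_jP^j \in I^{N+1}\A_K.$$
It follows that $Q - \sum_{|j|<N} a_jP^j$ lies in $\A \cap I^N\A_K$, which equals $I^N$ by Lemma \ref{lemma:finite}. Write this element as $\sum_{|j|=N} c_jP^j$ with $c_j \in \A$. Then $\sum_{|j|=N}(a_j-c_j)P^j$ belongs to $I^{N+1}\A_K$. By Lemma \ref{lemma:finite}(1), each $a_j - c_j$ belongs to $I\A_K$.
\end{proof}

For constant coefficients we obtain a factorization criterion.

\begin{corollary} \label{cor:factor}
Let $k=1$, let $P$ be a finite endomorphism, and let $Q \in \A$ and $h \in K[[X]]$. If $Q = h \circ P$ in $\Kb[[X-\alpha]]$ for every zero $\alpha \in \D$ of $P$, then $h$ is integral.
\end{corollary}

\begin{proof}
A constant that belongs to $\A + I\A_K$ lies in $\cO$, as we see by evaluating at $0$. So Proposition \ref{prop:division} applies inductively to the coefficients of $h$.
\end{proof}

\section{Attracting fixed points and logarithms} \label{sec:log}

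In one variable, the following linearization is due to Lubin \cite{lubin}.

\begin{proposition} \label{prop:log}
Let $f$ be an endomorphism of $\D^k$ such that $A = Df(0)$ lies in $\lambda \cdot \GL_k(\cO)$, with $0<|\lambda|<1$.
\begin{enumerate}
\item There is a unique $L \in K[[X]]^k$ with $L(0)=0$, $DL(0) = \Id$ and $L \circ f = AL$.
\item Every endomorphism $g$ commuting with $f$ satisfies $L \circ g = Dg(0)L$.
\item If $\lambda^{-1}Df$ is integral, then so is $DL$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a homogeneous polynomial map $H$ of degree $i \geq 2$ we have $\|AH\| = |\lambda|\,\|H\|$ and $\|H \circ A\| = |\lambda|^i\|H\|$. So the operator $H \mapsto AH - H \circ A$ is bijective in each degree $i \geq 2$, and (1) is obtained by solving degree by degree. The same fact shows that a formal map fixing $0$ and commuting with $A$ is linear. Applied to $L \circ g \circ L^{-1}$, this gives (2).

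Differentiating $L \circ f^{\circ n} = A^nL$ we get
$$DL = (\lambda^{-1}A)^{-n} \cdot (DL \circ f^{\circ n}) \cdot \lambda^{-n}Df^{\circ n}.$$
Under the hypothesis of (3), the two outer factors are integral. Since $f^{\circ n} = L^{-1}(A^nL)$ tends to $0$ coefficientwise, the middle factor tends to $\Id$ coefficientwise. Hence $DL$ is integral.
\end{proof}

We call $L$ the \emph{logarithm} of $f$. When $k=1$ it converges on $\D$, and its zeros are the roots $\alpha$ of the iterates of $f$, with order $m(\alpha)$ (see \cite{lubin}). We call these points simply the \emph{roots}.

For the rest of this section, $L \in K[[X]]^k$ is any tuple converging on $\D^k$ with $L(0)=0$ and $DL(0) = \Id$. For a $k \times k$ matrix $M$ over $K$ we put
$$[M] = L^{-1}(ML) \in K[[X]]^k.$$
When $[M]$ is integral, the identity $L \circ [M] = ML$ holds on all of $\D^k$.

If $DL$ is integral, convergence on $\D^k$ is automatic. Indeed, for $j_i \geq 1$ the series $j_i\,\partial^jL/j!$ is a divided derivative of $\partial L/\partial X_i$, so
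\begin{equation} \label{eq:taylor}
\frac{\partial^jL}{j!} \in \frac{1}{j_i}\,\A^k.
\end{equation}

\begin{definition}
An \emph{arc} is a tuple $\gamma \in (t\cO'[[t]])^k$ with nonzero reduction, where $\cO'$ is the ring of integers of a finite unramified extension of $K$. We say that $L$ has \emph{finite height} if $L \circ \gamma$ is unbounded for every arc $\gamma$.
\end{definition}

An endomorphism $P$ is finite if and only if $\overline P \circ \overline\gamma \neq 0$ for every arc $\gamma$. Indeed, if $P$ is finite, the ideal generated by $\overline P$ contains a power of each $X_i$. If it is not, then $\kappa[[X]]/(\overline P)$ has a one-dimensional quotient which is a domain. The normalization of this quotient is $\kappa'[[t]]$ with $\kappa'$ finite, and lifting the images of the $X_i$ gives an arc annihilated by $\overline P$.

\begin{lemma} \label{lemma:height}
Suppose that $f = [A]$ is a finite endomorphism for some matrix $A$ with $A^n \to 0$. Then $L$ has finite height.
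\end{lemma}

\begin{proof}
Let $\gamma$ be an arc such that $L \circ \gamma$ is bounded. The Gauss norm of $A^n(L \circ \gamma)$ tends to $0$. By the inverse function theorem $L^{-1}$ converges near $0$, so the Gauss norm of $f^{\circ n} \circ \gamma = L^{-1}(A^n (L \circ \gamma))$ tends to $0$ too. This is impossible because $f^{\circ n}$ is finite.
\end{proof}

\begin{lemma} \label{lemma:difference}
Suppose that $L$ has finite height and that $DL$ is integral. If $[M]$ and $[M']$ are integral and $\det(M-M') \neq 0$, then the componentwise difference $[M]-[M']$ is a finite endomorphism.
\end{lemma}

\begin{proof}
Otherwise there is an arc $\gamma$ such that $\varepsilon = [M] \circ \gamma - [M'] \circ \gamma$ is divisible by $\pi$. By Taylor's formula,
$$(M-M')(L \circ \gamma) = \sum_{|j| \geq 1} \Big(\frac{\partial^jL}{j!} \circ [M'] \circ \gamma\Big)\,\varepsilon^j.$$
The right-hand side is bounded by (\ref{eq:taylor}). So $L \circ \gamma$ is bounded, a contradiction.
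\end{proof}

\section{The group generated by a commuting pair} \label{sec:group}

In this section $k=1$, and $f,g$ are nonzero commuting endomorphisms satisfying (\ref{eq:disjoint}). We assume that $f$ is finite and that $\lambda = f'(0)$ satisfies $0<|\lambda|<1$. The roots may be multiple. Let $L$ be the logarithm of $f$. Then $f = [\lambda]$ and $g = [\mu]$ with $\mu = g'(0) \neq 0$, and (\ref{eq:disjoint}) means that $\lambda^n \neq \mu^m$ for $n \geq 0$ and $m \geq 1$.

The following result is the counterpart of the compactness lemma of \cite{kaufmann}.

\begin{proposition} \label{prop:unit}
There is a unit $\chi \in \cO^\times$, not a root of unity, such that $[\chi]$ is integral.
\end{proposition}

We first isolate two properties of the series $[a]$.

\begin{lemma} \label{lemma:brackets}
Let $a,b \in K^\times$ be such that $[a]$ and $[b]$ are integral.
\begin{enumerate}
\item If $|a| = |b|$, then $|[a]|_r = |[b]|_r$ for all $0<r<1$.
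\item If $[a]$ is finite and every zero of $[a]$ in $\D$ is a zero of $[b]$, then $[b/a]$ is integral.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|L|_{|[a]|_r} = |a|\,|L|_r$, and $r \mapsto |L|_r$ is strictly increasing. This gives (1).

Let $\alpha$ be a zero of $[a]$. Both $[a]$ and $[b]$ vanish at $\alpha$, and $L \circ [b] = (b/a)\, L \circ [a]$ on $\D$. We may therefore apply the formal series $L^{-1}$ to get $[b] = [b/a] \circ [a]$ in $\Kb[[X-\alpha]]$. Now (2) follows from Corollary \ref{cor:factor}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unit}]
If $|\mu|=1$ we take $\chi = \mu$. Otherwise we replace $f$ and $g$ by iterates, which does not change $L$, so that $|\lambda| = |\mu|$. The unit $\xi = \mu/\lambda$ is not a root of unity.

Choose $\rho<1$ such that all the zeros of $f$ lie in $\{|x| \leq \rho\}$. This disc contains finitely many zeros of $L$, so there is $c \geq 1$ such that $f^{\circ c}$ vanishes at all of them.

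Let $\alpha \neq 0$ be a zero of $f^{\circ n}$ and put $r = |\alpha|$. We claim that $|f^{\circ n}|_r \leq \rho$. If not, then $|f^{\circ i}|_r > \rho$ for all $i \leq n$, because this sequence is nonincreasing. By Proposition \ref{prop:newton} and induction on $i$ we get $|f^{\circ i}(\alpha)| = |f^{\circ i}|_r$ for all $i \leq n$, which is false for $i=n$. This proves the claim. By Lemma \ref{lemma:brackets}(1),
$$|g^{\circ n}(\alpha)| \leq |g^{\circ n}|_r = |f^{\circ n}|_r \leq \rho.$$
As $g^{\circ n}(\alpha)$ is a zero of $L$, it is a zero of $f^{\circ c}$.

Thus $f^{\circ c} \circ g^{\circ n}$ vanishes at every zero of $f^{\circ n}$. By Lemma \ref{lemma:brackets}(2), the series $h_n = [\lambda^c\xi^n]$ is integral for every $n \geq 0$. Moreover $|h_n|_r = |f^{\circ c}|_r$ for all $r$. So $h_n$ is finite, and its zeros are zeros of $L$ lying in a closed disc of radius less than $1$ that does not depend on $n$. There are only finitely many such sets of zeros. Hence $h_n$ and $h_{n'}$ have the same zeros for some $n<n'$, and Lemma \ref{lemma:brackets}(2) shows that $[\xi^{n'-n}]$ is integral.
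\end{proof}

The existence of this automorphism restricts the critical points of $f$. The following observation is known, cf.\ \cite{lubin} and \cite{berger19}.

\begin{corollary} \label{cor:critical}
Every zero of $f'$ or of $L'$ in $\D$ is a root. If all the roots are simple, then $\lambda^{-1}f'$ is integral.
\end{corollary}

\begin{proof}
Let $u = [\chi]$ be given by Proposition \ref{prop:unit}. We have $(f' \circ u)\,u' = (u' \circ f)\,f'$, and $u'$ does not vanish on $\D$. So $u$ permutes the finitely many zeros of $f'$. Such a zero $x$ satisfies $L(x) = \chi^nL(x)$ for some $n \geq 1$, hence $L(x)=0$.

For any $x \in \D$ we have $\lambda^nL'(x) = L'(f^{\circ n}(x)) \prod_{i<n} f'(f^{\circ i}(x))$. The first factor on the right is nonzero for large $n$, since $f^{\circ n}(x) \to 0$. So a zero of $L'$ is an iterated preimage of a zero of $f'$, hence a root.

A zero of $f'$ is a multiple root. If there is none, then $\|f'\| = |\lambda|$ by Proposition \ref{prop:newton}(3).
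\end{proof}

\section{Integrality of the group law} \label{sec:integrality}

We return to an arbitrary dimension $k$. The purpose of this section is to prove the following criterion, in which no noninvertible map appears.

\begin{theorem} \label{thm:integrality}
Let $L \in K[[X]]^k$ satisfy $L(0)=0$ and $DL(0) = \Id$. Assume that $DL$ is integral and that $L$ has finite height. Assume also that $u = [B]$ is integral for some $B \in \GL_k(\cO)$ with no root of unity among its eigenvalues. Then
$$F(X,Y) = L^{-1}\big(L(X)+L(Y)\big)$$
is a formal group over $\cO$ of finite height.
\end{theorem}

We keep these hypotheses throughout the section. Consider the Taylor expansion
$$\Delta(X,Y) = L(X+Y) - L(X) = \sum_{|j| \geq 1} \frac{\partial^jL(X)}{j!}\,Y^j.$$
Although $L$ is unbounded, (\ref{eq:taylor}) shows that $\Delta \in \A_K[[Y]]^k$. Its linear part in $Y$ is $DL(X)$, which lies in $\GL_k(\A)$. So $\Delta$ has an inverse $E \in \A_K[[Y]]^k$ for composition in $Y$. For a $k \times k$ matrix $M$ over $K$, put
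$$\Phi_M(X,Y) = E\big(X, M\Delta(X,Y)\big) = \sum_{|j| \geq 1} a_j(M)\,Y^j.$$
Each $a_j(M) \in \A_K^k$ is a polynomial in the entries of $M$ with coefficients in $\A_K^k$. In particular it depends continuously on $M$ for the Gauss norm. By construction,
\begin{equation} \label{eq:homothety}
L\big(X + \Phi_M(X,Y)\big) - L(X) = M\big(L(X+Y) - L(X)\big).
\end{equation}
In other words, $\Phi_M$ is the linear map $M$ centered at the point $X$, for the affine structure defined by $L$.

\subsection{Iterates close to the identity}
For $n \geq 1$ set
$$B_n = B^{n!}, \qquad w_n = [B_n], \qquad P_n = w_n - X, \qquad Q_n = w_n \circ w_n - X.$$
The map $w_n$ is an iterate of $u$, so $P_n$ and $Q_n$ are integral. Let $I_n \subset \A$ be the ideal generated by the components of $P_n$, and let $\mathfrak m$ be the maximal ideal of $\kappa[[X]]$.

\begin{lemma} \label{lemma:recurrence}
Each $P_n$ is a finite endomorphism. We have $B_n \to \Id$, and for every $r \geq 1$ the reduction of $I_n$ is contained in $\mathfrak m^r$ when $n$ is large.
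\end{lemma}

\begin{proof}
Since $\det(B_n - \Id) \neq 0$, the first assertion follows from Lemma \ref{lemma:difference}. The others hold because the groups $\GL_k(\cO/\pi^r\cO)$ and $\mathrm{Aut}_\kappa(\kappa[[X]]/\mathfrak m^r)$ are finite.
\end{proof}

\begin{lemma} \label{lemma:three-points}
Let $M_n = \Id + B_n$. For every zero $\alpha \in \D^k$ of $P_n$ we have
$$Q_n = \sum_{|j| \geq 1} a_j(M_n)\,P_n^j \quad \text{in } \Kb[[X-\alpha]]^k.$$
\end{lemma}

\begin{proof}
The point $\alpha$ is fixed by $w_n$, so $P_n$ and $Q_n$ both vanish at $\alpha$. Working in $\Kb[[X-\alpha]]$, we may therefore substitute them for $Y$ in any element of $\A_K[[Y]]$. Since $L \circ w_n = B_nL$ on $\D^k$, Taylor's formula at $\alpha$ gives
$$\Delta(X,P_n) = (B_n - \Id)\,L \quad \text{and} \quad \Delta(X,Q_n) = (B_n^2 - \Id)\,L.$$
Thus $\Delta(X,Q_n) = M_n\,\Delta(X,P_n)$. It remains to apply $E(X,\cdot)$ to both sides.
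\end{proof}

The point of this lemma is that the same bounded coefficients $a_j(M_n)$ serve at all the fixed points of $w_n$.

\subsection{Reflections and the group law}

\begin{proposition} \label{prop:reflection}
The series $\Phi_{2\Id}$ is integral.
\end{proposition}

\begin{proof}
Write $a_j = a_j(2\Id)$. Let $N \geq 1$ and suppose that $a_j$ is integral for all $|j|<N$. We prove the same for $|j|=N$.

Since $M_n \to 2\Id$, for all large $n$ the differences $a_j(M_n) - a_j$ with $|j| \leq N$ are integral. In particular $a_j(M_n)$ is integral for $|j|<N$. By Lemmas \ref{lemma:recurrence} and \ref{lemma:three-points}, we can apply Proposition \ref{prop:division} to $P_n$ and to each component of $Q_n$. It shows that for $|j|=N$ the components of $a_j(M_n)$ lie in $\A + I_n\A_K$. The same is then true of the components of $a_j$.

Let $a$ be one of the latter, and suppose that it is not integral. There is $s \geq 1$ such that $\pi^sa$ is integral with nonzero reduction. For large $n$ write $a = c_n + i_n$ with $c_n \in \A$ and $i_n \in I_n\A_K$. By Lemma \ref{lemma:finite}(2),
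$$\pi^sa - \pi^sc_n = \pi^si_n \in \A \cap I_n\A_K = I_n.$$
So the reduction of $\pi^sa$ belongs to the reduction of $I_n$ for all large $n$. By Lemma \ref{lemma:recurrence} it lies in every power of $\mathfrak m$, hence it is zero. This contradiction completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:integrality}]
By Proposition \ref{prop:reflection}, the series $S(X,Z) = X + \Phi_{2\Id}(X,Z-X)$ is integral. By (\ref{eq:homothety}) it satisfies
$$L\big(S(X,Z)\big) = 2L(Z) - L(X).$$
It follows that $[-1](X) = S(X,0)$ and $[2](Z) = S(0,Z)$ are integral, and so is
$$S\big([-1](Y),X\big) = F\big([2](X),Y\big).$$

On the other hand $F(X,Y) = X + E(X,L(Y))$, so we can write $F(X,Y) = \sum_j F_j(X)Y^j$ with $F_j \in \A_K^k$. We have just seen that every $F_j \circ [2]$ is integral. The endomorphism $[2]$ is finite, by Lemma \ref{lemma:difference} with $M = 2\Id$ and $M'=0$. Hence every $F_j$ is integral, by Lemma \ref{lemma:finite}(3).

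Thus $F$ is a formal group over $\cO$. In particular $[p]$ is integral, and it is finite by Lemma \ref{lemma:difference}.
\end{proof}

\begin{remark} \label{rmk:infinite-height}
The hypothesis of finite height cannot be removed, and neither can the hypothesis $\overline f \neq 0$ in Theorem \ref{thm:main}. Let $p$ be odd and let $L = X + X^{2p}/p$, whose derivative is a unit of $\Z_p[[X]]$. The Gauss norms of the coefficients of $E$ grow at most geometrically. So for large $N$ the commuting series
$$f = [p^N] = E(0,p^NL) \quad \text{and} \quad u = [1+p^N] = X + E(X,p^NL)$$
are integral, and the roots are simple. But $L$ has exactly $2p$ zeros in $\D$, whereas the zeros of the logarithm of a formal group form a $p$-group.

If $f'(0)$ is a uniformizer, as in Sarkis's formulation, the case $\overline f = 0$ is harmless. Indeed, $f/\lambda X$ is then integral, hence so is $L = \lim \lambda^{-n}f^{\circ n}$, and $F$ is isomorphic over $\cO$ to the additive group.
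\end{remark}

\section{Multiple roots} \label{sec:multiple}

In this section $k=1$ and $f = [\lambda]$, $g = [\mu]$ are as in Section \ref{sec:group}. We denote by $q \geq 2$ the Weierstrass degree of $f$.

\subsection{Passing to a cyclic cover}

\begin{proposition} \label{prop:cover}
Suppose that $m(\alpha)=e$ for all but finitely many roots $\alpha$. After a finite extension of $K$, there are series $h,\widetilde f,\widetilde g \in T\cO[[T]]$ such that
$$f \circ h = h \circ \widetilde f, \qquad g \circ h = h \circ \widetilde g,$$
and the pair $\widetilde f,\widetilde g$ satisfies the hypotheses of Theorem \ref{thm:main}. The map $h$ is the quotient of the disc by a cyclic group of order $e$ of invertible endomorphisms commuting with $\widetilde f$.
\end{proposition}

The proof uses the formula for the vanishing cycles of a curve, which we now recall.

\begin{theorem} \label{thm:milnor}
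Let $R$ be a normal domain which is a finite extension of $\cO[[X]]$. Let $\mathcal Y$ be its generic fiber, viewed as an analytic curve over $\C_p$, and assume that $\mathcal Y$ is connected. After replacing $K$ by a finite extension and $R$ by the normalization of its base change, the local ring $R/\pi R$ is reduced with residue field $\kappa$, and for every prime $\ell \neq p$
$$\dim H^1_{\text{\rm \'et}}(\mathcal Y,\Z/\ell) = 2\delta - \nu + 1.$$
Here $\delta$ is the colength of $R/\pi R$ in its normalization and $\nu$ is its number of geometric branches.
\end{theorem}

Reducedness comes from Epp's theorem \cite{epp}. The ring $R$ is then a completed local ring of an algebraic curve over $\cO$ (see \cite{saidi}). The cohomology of $\mathcal Y$ is the stalk of the nearby cycles of this curve \cite{berkovich}, and its dimension is computed in \cite{kato}.

Since $\delta \geq \nu - 1$, the right-hand side is at least $\delta$. So if the cohomology group vanishes, then $R/\pi R \simeq \kappa[[T]]$, and therefore $R \simeq \cO[[T]]$.

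\begin{proof}[Proof of Proposition \ref{prop:cover}]
Every root $\alpha$ has infinitely many iterated preimages, and their multiplicities are multiples of $m(\alpha)$. Hence $m(\alpha)$ divides $e$. Consider
$$b = \frac{L^{e-1}}{(L')^e}.$$
By Corollary \ref{cor:critical}, $b$ has no zero or pole in $\D$ outside the roots. At a root $\alpha$ its order is $e - m(\alpha) \geq 0$. So $b$ is analytic with finitely many zeros, and $b \in \A_K$ by Proposition \ref{prop:newton}. Differentiating $L \circ f = \lambda L$ and $L \circ g = \mu L$ we find
\begin{equation} \label{eq:b}
b \circ f = \lambda^{-1}(f')^e\,b, \qquad b \circ g = \mu^{-1}(g')^e\,b.
\end{equation}

Enlarge $K$ so that it contains all the $e$-th roots of $1$, $\lambda$ and $\mu$. Adjoin to the fraction field of $\A$ an element $y$ with $y^e = b$, and let $R$ be the integral closure of $\A$ in the resulting field. The order of $b$ at $0$ is $e-1$, which is prime to $e$. So the extension is cyclic of degree $e$, and the corresponding cover $\mathcal Y$ of the disc has a single point $o$ above $0$. In particular $\mathcal Y$ is connected, and so is the preimage $\mathcal Y_r$ of each disc $\{|x| \leq r\}$.

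By (\ref{eq:b}), the substitutions $X \mapsto f$ and $X \mapsto g$ extend to $R$ through
$$y \mapsto \lambda^{-1/e}f'\,y \quad \text{and} \quad y \mapsto \mu^{-1/e}g'\,y.$$
We obtain maps $\widetilde f$ and $\widetilde g$ of $\mathcal Y$ that fix $o$. They commute with the Galois group, and with each other by the chain rule. The map $\widetilde f$ is finite of degree $q$.

\textbf{Claim.} After a finite extension of $K$ we have $R \simeq \cO[[T]]$.

Let $\ell$ be a prime not dividing $pq$. The group $H = H^1_{\text{\rm \'et}}(\mathcal Y,\Z/\ell)$ is finite by Theorem \ref{thm:milnor}. The composition of $\widetilde f^*$ with the trace is multiplication by $q$, so $\widetilde f^*$ is injective on $H$. Hence $(\widetilde f^{\circ N})^*$ is the identity of $H$ for some $N \geq 1$.

Take a class in $H$, viewed as a $\Z/\ell$-torsor. It is trivial over a neighborhood of $o$. For each $r<1$, a sufficiently high iterate of $\widetilde f^{\circ N}$ sends $\mathcal Y_r$ into this neighborhood, because $|f^{\circ n}|_r \to 0$. So the torsor is trivial over $\mathcal Y_r$. As the $\mathcal Y_r$ are connected, the sections through a fixed point of the fiber over $o$ glue to a global section. Thus $H=0$, and the claim follows from Theorem \ref{thm:milnor}.

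Choose $T$ vanishing at $o$ and write $X = h(T)$. The maps $\widetilde f$, $\widetilde g$ and the elements of the Galois group become series in $T\cO[[T]]$, and the required identities hold. The pair $\widetilde f,\widetilde g$ satisfies (\ref{eq:disjoint}), since a common iterate would descend to $f$ and $g$. The series $\widetilde f$ is finite, and it is noninvertible because $\widetilde f'(0)^e = \lambda$.

It remains to check that the roots are simple. Above a root $\alpha$, the ramification index of $h$ is $e/\gcd(e,e-m(\alpha)) = e/m(\alpha)$. So every zero of $L \circ h$ has order exactly $e$. Comparing orders in the identity $(L \circ h) \circ \widetilde f^{\circ n} = \lambda^n\,(L \circ h)$ shows that every zero of $\widetilde f^{\circ n}$ is simple.
\end{proof}

\subsection{Counting the multiplicities}

\begin{proposition} \label{prop:count}
Let $\pi^s$ be the largest power of $\pi$ dividing $f'$. The function $\alpha \mapsto m(\alpha)$ is bounded, and it takes at most $s$ values infinitely often. In particular, condition {\rm (1)} of Theorem \ref{thm:multiple} holds if $f'$ is nonzero modulo $\pi^2$.
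\end{proposition}

\begin{proof}
The zeros of $f'$ are finite in number, and an orbit visits each of them at most once. So $m$ is bounded.

Call \emph{level} of a root $\alpha$ the least $n$ with $f^{\circ n}(\alpha)=0$. By Corollary \ref{cor:critical} there is $c \geq 1$ such that all the zeros of $f'$ are roots of level at most $c$. A root $\beta$ of level $n \geq c$ has $q$ distinct preimages. They have level $n+1$ and multiplicity $m(\beta)$, and their valuations add up to $v(\beta)$. So the sum $s_i$ of the valuations of the roots of level $n$ and multiplicity $i$, each counted once, is independent of $n \geq c$. It is an integer, because this set of roots is stable under the Galois group of $K$. It is positive exactly when the value $i$ is taken infinitely often.

By Proposition \ref{prop:newton}(3), the valuations of the zeros of $f^{\circ n}/X$, with multiplicities, add up to $nv(\lambda)$. Those of the zeros of $(f^{\circ n})'$ add up to $n(v(\lambda)-s)$, since this series has Gauss norm $|\pi|^{ns}$. A nonzero root $\alpha$ of level at most $n$ is counted $m(\alpha)$ times in the first sum and $m(\alpha)-1$ times in the second. The other zeros of $(f^{\circ n})'$ have bounded order and level between $n+1$ and $n+c$. Subtracting the two sums gives $n\sum_i s_i = ns + O(1)$. Hence $\sum_i s_i = s$.
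\end{proof}

This applies, for instance, whenever $K$ is unramified over $\Q_p$ and $q=p$.

\section{Proofs of the main theorems}

We can now assemble the preceding results, starting with the case of several variables.

\begin{proof}[Proof of Theorem \ref{thm:several}]
Let $L$ be the logarithm of $f$. By Proposition \ref{prop:log}, $DL$ is integral and we have $f = [Df(0)]$ and $u = [Du(0)]$. By Lemma \ref{lemma:height}, $L$ has finite height. Theorem \ref{thm:integrality} shows that $L$ is the logarithm of a formal group over $\cO$ of finite height. As $L$ linearizes $f$ and $u$, they are endomorphisms of this group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $0$ is a simple root and $f$ is noninvertible, $\lambda = f'(0)$ satisfies $0<|\lambda|<1$. Let $L$ be the logarithm of $f$. Proposition \ref{prop:unit} gives an invertible endomorphism $u = [\chi]$, where $\chi$ is not a root of unity, and $u$ commutes with $f$. By Corollary \ref{cor:critical}, $\lambda^{-1}f'$ is a unit of $\A$. So Theorem \ref{thm:several} applies to $f$ and $u$, and $L$ is the logarithm of a formal group $F$ over $\cO$ of finite height. Since $L \circ g = g'(0)L$, the series $g$ is also an endomorphism of $F$.

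If $f$ is an endomorphism of another formal group over $\cO$, the logarithm of that group linearizes $f$. It equals $L$ by Proposition \ref{prop:log}, so the group is $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:multiple}]
Assume (1), and let $h$, $\widetilde f$, $\widetilde g$ be given by Proposition \ref{prop:cover}. By Theorem \ref{thm:main}, $\widetilde f$ and $\widetilde g$ are endomorphisms of a formal group $F$ of finite height. The elements of the Galois group of $h$ commute with $\widetilde f$, so they are automorphisms of $F$ by Proposition \ref{prop:log}(2). This proves (2) and the last assertion.

Conversely, assume (2). Let $e$ be the order of $h$ at $0$ and let $a = \widetilde f'(0)$, so that $a^e = f'(0)$. The series $G = L \circ h \circ \log_F^{-1}$ satisfies $G(aX) = a^eG(X)$. Since $0<|a|<1$, it is a monomial, that is,
$$L \circ h = c\,(\log_F)^e \quad \text{for some } c \neq 0.$$
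The series $\log_F$ is unbounded by Lemma \ref{lemma:height}, applied to multiplication by $p$. Hence $h$ has nonzero reduction, and it maps $\D$ onto $\D$ with finitely many critical values. The zeros of $\log_F$ are simple, because its derivative is a unit. So every zero of $L$ that is not a critical value of $h$ has order $e$, which is (1).
\end{proof}

\end{document}
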